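\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{asmp}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Pat}{\mathcal P}
\newcommand{\fE}{\mathfrak E}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}

\title{Uniqueness and Existence of Brownian Motion on\\ Scale-irregular and Borderless Sierpi\'nski Carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Sierpi\'nski carpet built from an arbitrary sequence of symmetric non-diagonal patterns carries at most one locally symmetric diffusion, up to a linear change of time. The carpet may lie in any dimension, need not be self-similar and need not contain the borders of the cube. For connected patterns of bounded size we also construct this diffusion, as the limit of the random walks on the approximating graphs.
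\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation and Overview}
Our goal is to show that the reflection symmetries of a Sierpi\'nski carpet determine its Brownian motion, with no help from self-similarity or from borders. We begin with uniqueness, for carpets whose pattern may change arbitrarily from one scale to the next. We then turn to existence and to the convergence of random walks.

Brownian motion on generalized Sierpi\'nski carpets was constructed by Barlow--Bass \cite{BB89,BB99} and by Kusuoka--Zhou \cite{KZ92} through subsequential limits. Its uniqueness stayed open for twenty years, until Barlow--Bass--Kumagai--Teplyaev \cite{BBKT10} proved that the locally symmetric Dirichlet form is unique up to a constant. Their theorem is what identifies the limit in the convergence and homogenization results of Cao--Chen \cite{CC24,CC26}. It concerns carpets generated by a single pattern which contains the edges of the unit cube (the \emph{borders included} condition). Its proof establishes a Harnack inequality and heat kernel bounds for every candidate form, and the borders provide the routes along which the process is steered to obtain the Harnack inequality.

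Much less is known once either restriction is dropped. Hambly--Kumagai--Kusuoka--Zhou \cite{HKKZ00} constructed diffusions on homogeneous random carpets, in which the pattern depends on the scale and the borders are kept. Kigami \cite{K23} and Kigami--Ota \cite{KO25} obtained energies on classes of self-similar sets without borders; these give Dirichlet forms when the Ahlfors regular conformal dimension is less than two. Further uniqueness theorems are due to Steinhurst \cite{S11} for Laakso spaces and to Cao--Qiu \cite{CQ24} for self-similar resistance forms on planar unconstrained carpets, which contain their borders; see also Yang \cite{Y26} for $p$-energies. To our knowledge, uniqueness has been open both for scale-irregular carpets and for borderless carpets, and so has existence for borderless carpets in general dimension.

We settle these questions by a method which uses no Harnack inequality, resistance estimate or heat kernel bound. We fold the carpet onto a small simplex and condition a stationary diffusion on the \emph{entire} folded path. The only randomness left is the simplex in which the diffusion lies, and it evolves like a time-inhomogeneous walk on a finite graph. Each time the folded path has visited all facets, this walk has dissipated a definite amount of graph energy. As in Lyons--Zheng \cite{LZ88}, the estimates come from stationarity and a martingale running backwards in time. They show that all locally symmetric diffusions have Dirichlet forms comparable to one $\Gamma$-limit of graph energies, with constants depending only on the dimension. From comparability we pass to uniqueness by the subtraction argument of \cite{BBKT10}. For existence we use the level-by-level coupling scheme of \cite{BB99}, with the same conditioning in place of the moves along the borders.

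\subsection{Main Results}
Let $d\ge2$ and let $b_n\ge 2$ $(n\ge1)$ be integers. For each $n$, divide $[0,1]^d$ into $b_n^d$ equal closed cubes and select a family $\Pat_n$ of at least two of them, called a \emph{pattern}. Put $\QQ_0=\{[0,1]^d\}$, and obtain $\QQ_n$ by replacing every cube of $\QQ_{n-1}$ with a homothetic copy of $\Pat_n$. The cubes of $\QQ_n$ have side $\ell_n=(b_1\cdots b_n)^{-1}$. We set
\[
F_n=\bigcup_{Q\in\QQ_n}Q,\qquad F=\bigcap_{n\ge0}F_n .
\]
Let $\mu$ be the law of the point of $F$ determined by a uniformly chosen nested sequence $Q_n\in\QQ_n$. A family of cubes is \emph{face-connected} if any two members are joined by a chain of members in which consecutive cubes share a $(d-1)$-dimensional face.

\begin{asmp}\label{A1} For every $n\ge1$:
\begin{itemize}
\item[(S)] $\Pat_n$ is invariant under the isometries of $[0,1]^d$;
\item[(ND)] for every point $x$, the cubes of $\Pat_n$ containing $x$ are face-connected.
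\end{itemize}
\end{asmp}

Barycentric subdivision cuts each cube of $\QQ_n$ into $2^dd!$ congruent simplices. We call them \emph{chambers} of level $n$ and write $\CC_n$ for the set of them. A vertex has \emph{type} $j\in I:=\{0,\dots,d\}$ if it is the centre of a $j$-dimensional face of a cube. Each chamber has one vertex of each type. Let $\Delta=\{z\in[0,1]^I:\sum_jz_j=1\}$, and let $\iota_c:\Delta\to c$ be the affine map which sends the $j$-th vertex of $\Delta$ to the vertex of $c$ of type $j$. The inverses of these maps fit together to a continuous \emph{folding map} $\pi_n:F_n\to\Delta$. For a function $f$ on $F$, define
\[
\Theta_nf(x)=\frac1{|\CC_n|}\sum_{c\in\CC_n}f(\iota_c\pi_nx).
\]
As in \cite{BBKT10}, local symmetry is expressed through such averaging operators.

\begin{defn}
A \emph{locally symmetric diffusion} is a conservative Feller process on $F$ with continuous paths, whose semigroup $\{T_t\}$ is not the identity and satisfies $T_t\Theta_n=\Theta_nT_t$ on $C(F)$ for all $t$ and $n$.

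We write $\fE$ for the set of non-zero regular local Dirichlet forms $\E$ on $L^2(F,\mu)$, not necessarily symmetric, whose domain contains $1$ and is preserved by every $\Theta_n$, and which satisfy
\[
\E(1,u)=\E(u,1)=0,\qquad \E(\Theta_nu,v)=\E(u,\Theta_nv)
\]
for all $n$ and all $u,v$ in the domain.
\end{defn}

\begin{thm}[Uniqueness]\label{T1} Suppose Assumption \ref{A1}.
\begin{itemize}
\item[(i)] Every element of $\fE$ is symmetric, and any two elements are proportional.
\item[(ii)] Every locally symmetric diffusion is associated with an element of $\fE$. Hence the semigroups of any two such diffusions satisfy $T'_t=T_{\lambda t}$ for some $\lambda>0$.
\end{itemize}
\end{thm}

Existence requires connectedness, and we also bound the size of the patterns.

\begin{asmp}\label{A2}
We have $\sup_nb_n<\infty$. Every $\Pat_n$ is face-connected and contains a cube which meets the boundary of $[0,1]^d$.
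\end{asmp}

Let $G_m$ be the graph on $\CC_m$ in which two chambers are adjacent if they share a facet. Let $W^m$ be the continuous-time walk which crosses each edge of $G_m$ at rate $1/2$. Fix $z_m\in\pi_m(F)$ with positive coordinates and identify $c\in\CC_m$ with the point $\iota_cz_m\in F$.

\begin{thm}[Existence and convergence]\label{T2}
Under Assumptions \ref{A1} and \ref{A2}, there is a locally symmetric diffusion $X$ on $F$. Moreover, there are $\beta_m>0$ such that, whenever $W^m_0=x_m\to x$, the processes $(W^m_{\beta_mt})_{t\ge0}$ converge in law, in the Skorokhod space, to $X$ started at $x$.
\end{thm}

\begin{rem}
\begin{itemize}
\item[(i)] Theorem \ref{T1} puts no bound on $b_n$. It contains the uniqueness statement of \cite{BBKT10} (Example \ref{E1}), which is not used in the proof.
\item[(ii)] We do not claim heat kernel estimates, nor existence for unbounded $b_n$.
\end{itemize}
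\end{rem}

\subsection{Organization of the Paper}
Section \ref{S2} collects the geometry of chambers and the facts we need on Dirichlet forms and $\Gamma$-convergence. In Section \ref{S3} we condition on the folded path and prove the basic energy estimates. Section \ref{S4} turns them into a comparison of forms, and Section \ref{S5} completes the proof of Theorem \ref{T1}. Theorem \ref{T2} is proved in Section \ref{S6}. Examples are given in Section \ref{S7}.

\section{Notation \& Preliminary Results}\label{S2}
Assumption \ref{A1} is in force throughout. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of the real space $L^2=L^2(F,\mu)$. Up to the end of Section \ref{S5}, $C$ denotes constants depending only on $d$.

\subsection{The Measure and the Folding Operators}
Two intersecting cubes of $\QQ_n$ are exchanged by an isometry which fixes their intersection pointwise. By (S), the set $F\cap Q$ is therefore exactly the carpet built inside $Q\in\QQ_n$. The map $\iota_{c'}\iota_c^{-1}$ extends to an isometry between the cubes containing $c$ and $c'$, so it carries $F\cap c$ onto $F\cap c'$. In particular $\Theta_n$ is well defined and preserves $C(F)$.

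The measure $\mu$ has full support and vanishes on hyperplanes. Indeed, let $\mu_Q$ be the law of the random point given that $Q$ is chosen. If $\mu(H)>0$ for a hyperplane $H$, martingale convergence gives a cube $Q$ with $\mu_Q(H)>1-(2^dd!)^{-1}$. The images of $H$ under the isometries of $Q$ then have an intersection of positive $\mu_Q$-measure. This intersection is an invariant proper affine subspace, so it is the centre of $Q$. But $\mu_Q$ has no atoms, because a point lies in at most $2^d$ cubes of each level and each pattern has at least two cubes.

It follows that $\Theta_n$ is the conditional expectation given $\pi_n$. We have $\Theta_nf\to\int f\,d\mu$ uniformly for $f\in C(F)$, and hence in $L^1$ for $f\in L^1$. The space $H_n$ of real functions on $\CC_n$, with the uniform probability measure, embeds isometrically into $L^2$.

\subsection{Graph Energies}
For $J\subsetneq I$, write $c\sim_Jc'$ if $c$ and $c'$ have the same vertex of type $i$ for every $i\notin J$. Let $P_J$ be the orthogonal projection of $H_n$ which averages over the $\sim_J$-classes. We abbreviate $\sim_{\{j\}}$ and $P_{\{j\}}$ to $\sim_j$ and $P_j$. A $\sim_j$-class consists of one chamber or of two adjacent chambers. For $z\in\Delta$ put $J(z)=\{j:z_j=0\}\subsetneq I$. Then
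\begin{equation}\label{fibre}
\iota_cz=\iota_{c'}z\iff c\sim_{J(z)}c'.
\end{equation}
The graph energy is
\[
D_n(h)=\sum_{j\in I}\|h-P_jh\|^2\quad(h\in H_n),\qquad D_n=\infty\ \text{ on }L^2\setminus H_n .
\]

\begin{lem}\label{Lloc}
The cubes of $\QQ_n$ containing a given point are face-connected. Moreover,
\begin{equation}\label{PI}
\|h-P_Jh\|^2\le C\sum_{j\in J}\|h-P_jh\|^2\qquad(h\in H_n,\ J\subsetneq I).
\end{equation}
\end{lem}
\begin{proof}
Let $x\in F_n$. By induction, the cubes of $\QQ_{n-1}$ containing $x$ are face-connected. If two of them share a face, the reflection in that face fixes $x$ and exchanges their children, and a child containing $x$ shares a face with its mirror image. Inside each parent the children containing $x$ are face-connected by (ND). This proves the first claim.

Take $z$ with $J(z)=J$. By \eqref{fibre}, the $\sim_J$-class of $c$ consists of the chambers containing $x=\iota_cz$, and there are at most $C$ of them. Those in one cube are connected across facets containing $x$, as one sees by following a generic segment near $x$ inside the cube. If two cubes share a face containing $x$, some facet in that face contains $x$. By the first claim the whole class is connected across facets containing $x$, and crossing such a facet is a $\sim_j$-step with $j\in J$. Thus \eqref{PI} is the Poincar\'e inequality on connected graphs with at most $C$ vertices.
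\end{proof}

\subsection{Dirichlet Forms}
We follow \cite{MR92}. A Dirichlet form is a coercive closed form whose resolvent and co-resolvent are sub-Markovian. It is \emph{regular} if the continuous functions in its domain are dense both in the domain and in $C(F)$. It is \emph{local} if $\E(u,v)=0$ whenever $u$ and $v$ have disjoint supports. A coercive closed form is determined by its semigroup, and normal contractions do not increase $\E(u,u)$ for a Dirichlet form \cite[Chapter I]{MR92}. A regular local Dirichlet form is associated with a strong Markov process whose paths are continuous up to the lifetime, for quasi-every starting point \cite[Theorems IV.3.5 and V.1.11]{MR92}.

We call a strong Markov process on $F$ with initial law $\mu$ \emph{admissible} if it is stationary, has continuous paths, and its semigroup on $L^2$ is not the identity and commutes with every $\Theta_n$. Its semigroup is then strongly continuous on $L^2$.

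The process of any $\E\in\fE$ is admissible. Indeed, the identities defining $\fE$ say that the resolvent preserves $1$ and $\mu$ and commutes with $\Theta_n$. A locally symmetric diffusion started from $\mu$ is admissible as well, since letting $n\to\infty$ in $\Theta_nT_tf=T_t\Theta_nf$ shows that $\mu$ is invariant.

\subsection{$\Gamma$-convergence}
Let $r_n>0$. By \cite[Theorems 8.5 and 11.10]{DM93}, along a subsequence $r_nD_n$ $\Gamma$-converges to a lower semicontinuous quadratic form $\D:L^2\to[0,\infty]$. This means that
\begin{itemize}
\item[($\Gamma$1)] $\D(u)\le\liminf r_nD_n(u_n)$ whenever $u_n\to u$ in $L^2$;
\item[($\Gamma$2)] every $u$ admits a sequence $u_n\to u$ with $r_nD_n(u_n)\to\D(u)$.
\end{itemize}
The domain $\F=\{\D<\infty\}$ is a separable Hilbert space for the norm $(\D(u)+\|u\|^2)^{1/2}$. It need not be dense in $L^2$ in general.

\section{Conditioning on the Folded Path}\label{S3}
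In this section $X$ is admissible and $n$ is fixed. Put $Z_t=\pi_n(X_t)$, and let $\PP^Z$ be a regular conditional law of $X$ given the whole path $Z$. The first part of the next lemma is the intertwining argument of Rogers--Pitman \cite{RP81}.

\begin{lem}\label{Lcond}
\begin{itemize}
\item[(i)] For almost every $Z$ and all $t$, the law of $X_t$ under $\PP^Z$ is that of $\iota_cZ_t$ with $c$ uniform in $\CC_n$.
\item[(ii)] Let $\sigma$ be a bounded stopping time of $Z$. For almost every $Z$, the paths of $X$ before and after $\sigma$ are conditionally independent given $X_\sigma$ under $\PP^Z$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $t_1<\dots<t_k$, let $f\in C(F)$, and let $g_1,\dots,g_k$ be continuous functions of $\pi_n$. Write $\EE[f(X_{t_i})\prod_lg_l(X_{t_l})]$ in terms of the semigroup. The factor coming from the times after $t_i$ is a function of $\pi_n$. The operator $\Theta_n$ preserves $\mu$-integrals, and commutes with $T_t$ and with multiplication by functions of $\pi_n$. So $f$ may be replaced with $\Theta_nf$, which gives $\EE^Zf(X_t)=|\CC_n|^{-1}\sum_cf(\iota_cZ_t)$ almost surely. We apply this to rational $t$ and a countable dense set of $f$, and use the continuity of paths.

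(ii) By the strong Markov property, the past at $\sigma$ and the shifted path are conditionally independent given $X_\sigma$. This persists if we condition also on a function of the past and on a function of the shifted path. We take these to be $(\sigma,Z_{\cdot\wedge\sigma})$ and $Z_{\sigma+\cdot}$, which together determine $Z$.
\end{proof}

Let $V_t\subset H_n$ be the range of $P_{J(Z_t)}$. For $h\in V_t$ we write $h(X_t)$ for the common value of $h$ on the chambers containing $X_t$. By Lemma \ref{Lcond}(i) and \eqref{fibre}, this identifies $V_t$ isometrically with the functions of $X_t$ in $L^2(\PP^Z)$. For $s\le t$, define a contraction $K_{s,t}:V_s\to V_t$ by
\[
(K_{s,t}h)(X_t)=\EE^Z[h(X_s)\mid X_t].
\]
If $s\le\sigma\le\sigma'$ are bounded stopping times of $Z$, Lemma \ref{Lcond}(ii) gives
\begin{equation}\label{flow}
K_{s,\sigma'}=K_{\sigma,\sigma'}K_{s,\sigma}.
\end{equation}
Only countably many stopping times will occur, so null sets cause no difficulty.

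\begin{lem}\label{Lstep}
The following holds for almost every $Z$. Let $s<t$ and $J\subsetneq I$, and suppose that $J(Z_r)\subset J$ for all $r\in[s,t)$. Then for every $h\in V_s$ there is $h^*\in H_n$ with
\[
P_Jh^*=P_Jh,\qquad\|h^*\|\le\|h\|,\qquad K_{s,t}h=P_{J(Z_t)}h^* .
\]
\end{lem}
\begin{proof}
On the set where the $i$-th coordinate of $\pi_n$ is positive, the type-$i$ vertex of a chamber containing the point is unique and locally constant. So the vertices of types outside $J$ do not change during $[s,t)$. For $g$ in the range of $P_J$ and $r\in[s,t)$ we get $g(X_r)=g(X_s)$, and hence $(K_{s,r}h,g)=(h,g)$.

Let $h^*$ be a limit point of $K_{s,r}h$ as $r\uparrow t$. It has the first two properties. For $f\in C(F)$ and all $r\ge s$,
\[
\bigl(K_{s,r}h,\,(f(\iota_cZ_r))_c\bigr)=\EE^Z[h(X_s)f(X_r)] .
\]
Letting $r\uparrow t$ shows that $h^*-K_{s,t}h$ is orthogonal to $(f(\iota_cZ_t))_c$. These vectors exhaust $V_t$, which gives the third property.
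\end{proof}

Fix deterministic times $s<t$. Put $\sigma_0=s$, and let $\sigma_{k+1}$ be the first $r\ge\sigma_k$ such that every coordinate of $Z$ has vanished somewhere in $[\sigma_k,r]$. We call $[\sigma_k,\sigma_{k+1}]$ a \emph{cycle} and set
\[
N^n_{s,t}=\max\{k:\sigma_k\le t\}.
\]
This is the largest number of closed subintervals of $[s,t]$ with disjoint interiors in each of which every coordinate vanishes. It is finite, since some coordinate moves by at least $1/(d+1)$ in every cycle. During a cycle $X$ stays in the chambers around one vertex, so
\begin{equation}\label{disp}
|X_t-X_s|\le C\ell_n(N^n_{s,t}+1).
\end{equation}

\begin{prop}\label{Pcycle}
Write $N=N^n_{s,t}$. Almost surely, for all $h\in V_s$ and $g\in H_n$, the vectors $h_r=K_{s,r}h$ satisfy
\begin{align}
\sum_{k<N}D_n(h_{\sigma_k})&\le C\bigl(\|h\|^2-\|h_t\|^2\bigr),\label{low}\\
|(h-h_t,g)|&\le C(N+1)D_n(h)^{1/2}D_n(g)^{1/2}.\label{up}
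\end{align}
\end{prop}
\begin{proof}
Fix $k\le N$ and consider the interval $[\sigma_k,\sigma_{k+1}\wedge t]$. Put $\rho_0=\sigma_k$ and $J_0=J(Z_{\rho_0})$. As long as $J_{i-1}\ne I$ and $\rho_{i-1}<t$, define
\[
\rho_i=t\wedge\inf\{r>\rho_{i-1}:J(Z_r)\not\subset J_{i-1}\},\qquad J_i=J_{i-1}\cup J(Z_{\rho_i}).
\]
We reach $\sigma_{k+1}\wedge t$ in at most $d+1$ steps. Let $v_i=h_{\rho_i}$ and
$\delta_k^2=\|h_{\sigma_k}\|^2-\|h_{\sigma_{k+1}\wedge t}\|^2$.
By \eqref{flow} and Lemma \ref{Lstep} there are $v_i^*$ with
\[
P_{J_{i-1}}v_i^*=P_{J_{i-1}}v_{i-1},\qquad\|v_i^*\|\le\|v_{i-1}\|,\qquad v_i=P_{J(Z_{\rho_i})}v_i^* .
\]
By Pythagoras' theorem,
\begin{equation}\label{two}
\|v_{i-1}-v_i^*\|\le2\|v_{i-1}-P_{J_{i-1}}v_{i-1}\|,\qquad\|v_i^*-v_i\|\le\delta_k .
\end{equation}

We claim that
\begin{equation}\label{ind}
\|v_i-v_0\|\le C\delta_k,\qquad\|v_0-P_jv_0\|\le C\delta_k\quad(j\in J_i).
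\end{equation}
For $i=0$ both left sides vanish. Suppose \eqref{ind} holds for $i-1$. Then \eqref{PI} gives $\|v_{i-1}-P_{J_{i-1}}v_{i-1}\|\le C\delta_k$, and \eqref{two} gives the first bound for $i$. For $j\in J(Z_{\rho_i})$ we have $P_jv_i=v_i$, so $\|v_0-P_jv_0\|\le\|v_0-v_i\|$. This proves \eqref{ind}. The constant increases at most $d+1$ times.

If $k<N$, the last $J_i$ equals $I$, so $D_n(h_{\sigma_k})\le C\delta_k^2$. Summing over $k$ proves \eqref{low}.

The vectors $v_{i-1}-v_i^*$ and $v_i^*-v_i$ have norm at most $C\delta_k$, and each is orthogonal to the range of some $P_J$ with $J\subsetneq I$. By \eqref{PI}, their inner products with $g$ are at most $C\delta_kD_n(g)^{1/2}$ in modulus. Summing over $i$ and $k$, we get
\[
|(h-h_t,g)|\le C\delta\,(N+1)^{1/2}D_n(g)^{1/2},\qquad\delta^2:=\|h\|^2-\|h_t\|^2 .
\]
Since $\delta^2\le2(h-h_t,h)$, the choice $g=h$ yields $\delta\le C(N+1)^{1/2}D_n(h)^{1/2}$. This proves \eqref{up}.
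\end{proof}

\section{Comparison of Forms}\label{S4}
Let $r_n\to\infty$, and suppose that $r_nD_n$ $\Gamma$-converges to $\D$ along a subsequence. All limits in $n$ are taken along that subsequence. For an admissible $X$, put
\[
\E^t(u,v)=\frac1t(u-T_tu,v),\qquad
\gamma(X)=\sup_{s,R>0}\ \frac1s\limsup_{n\to\infty}\EE\Bigl[\frac{N^n_{0,s}}{r_n}\wedge R\Bigr]\in[0,\infty].
\]
Stationarity gives $2t\,\E^t(u,u)=\EE(u(X_t)-u(X_0))^2$.

\begin{prop}\label{Pcomp} With the convention $0\cdot\infty=0$, the following hold.
\begin{itemize}
\item[(i)] $\gamma(X)\D(u)\le C\liminf_{t\to0}\E^t(u,u)$ for all $u\in L^2$.
\item[(ii)] If $\gamma(X)<\infty$, then $|\E^t(u,v)|\le C\gamma(X)\D(u)^{1/2}\D(v)^{1/2}$ for all $u,v\in\F$ and $t>0$.
\end{itemize}
\end{prop}
\begin{proof}
(ii) Take $u_n\to u$ and $v_n\to v$ as in ($\Gamma$2). Almost surely $J(Z_0)=J(Z_t)=\emptyset$, so
\[
(u_n-T_tu_n,v_n)=\EE\,(v_n-K_{0,t}v_n,u_n).
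\]
Let $a>\D(u)^{1/2}\D(v)^{1/2}$. The integrand is bounded in modulus by $2\|u_n\|\|v_n\|$, and also by \eqref{up}. For a fixed large $R$ and all large $n$, it is therefore bounded by $Ca\bigl((N^n_{0,t}/r_n)\wedge R+1/r_n\bigr)$. Let $n\to\infty$ and then decrease $a$.

(i) Fix $0<a<\D(u)$ and $s,R>0$. By ($\Gamma$1) there is $\e>0$ such that, for all large $n$,
\begin{equation}\label{near}
r_nD_n(h)\ge a\quad\text{whenever }\|h-u\|\le4\e .
\end{equation}
Choose $g\in C(F)$ with $\|u-g\|<\e$. For $t\in(0,1)$ put $M=\lceil s/t\rceil$ and
\[
\omega_t=\sup\{|g(X_r)-g(X_{r'})|:\ |r-r'|\le t,\ r,r'\le s+1\}.
\]
For $0\le i<M$ and $r\in[it,(i+1)t]$, define $h^i_r\in V_r$ by $h^i_r(X_r)=\EE^Z[u(X_{it})\mid X_r]$. Let $\Omega_n$ be the event that
\[
\EE^Z\omega_t^2\le\e^2\quad\text{and}\quad\EE^Z(u-g)^2(X_{it})\le\e^2\ \text{ for all }i<M .
\]
By Lemma \ref{Lcond}(i), the last conditional expectation equals $\Theta_n((u-g)^2)(X_{it})$, which tends to $\|u-g\|^2$ in probability. Hence $\limsup_n\PP(\Omega_n^c)\le\e^{-2}\EE\omega_t^2$.

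The vector $g_r=(g(\iota_cZ_r))_c\in V_r$ satisfies $\|g_r-g\|\le\e$ for large $n$, uniformly in $r$ and $Z$. On $\Omega_n$,
\[
\|h^i_r-g_r\|\le\|u(X_{it})-g(X_r)\|_{L^2(\PP^Z)}\le2\e .
\]
So \eqref{near} applies to every $h^i_r$. By \eqref{low}, and since conditional expectation minimizes the mean square error, we have on $\Omega_n$
\[
\frac a{r_n}N^n_{it,(i+1)t}\le C\bigl(\|h^i_{it}\|^2-\|h^i_{(i+1)t}\|^2\bigr)
\le C\,\EE^Z\bigl(u(X_{it})-u(X_{(i+1)t})\bigr)^2 .
\]
Also $N^n_{0,s}\le M+\sum_{i<M}N^n_{it,(i+1)t}$. As $r_n\to\infty$, we obtain
\[
a\limsup_n\EE\Bigl[\frac{N^n_{0,s}}{r_n}\wedge R\Bigr]\le CMt\,\E^t(u,u)+aR\,\e^{-2}\EE\omega_t^2 .
\]
As $t\to0$ we have $Mt\to s$, and $\EE\omega_t^2\to0$ by the continuity of paths. The claim follows.
\end{proof}

We have no resistance estimates from which to read off the right $r_n$. Instead we let one process choose it.

\begin{lem}\label{Lnorm}
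If an admissible process exists, then $r_n\to\infty$ can be chosen so that $\F$ is dense in $L^2$ and $\D$ does not vanish identically on $\F$.
\end{lem}
\begin{proof}
Let $X$ be admissible. Choose $s>0$ and $p$ with $\PP(X_s=X_0)<p<1$. Let $r_n$ be the least positive integer with $\PP(N^n_{0,s}\le r_n)\ge p$. By \eqref{disp}, $r_n\to\infty$. Pass to a $\Gamma$-convergent subsequence. For large $n$ we have $\PP(N^n_{0,s}\ge r_n)>1-p$, so $\gamma(X)>0$. By Proposition \ref{Pcomp}(i), $\F$ contains the domain of the generator and is dense.

Suppose $\D=0$ on $\F$. Then $\D=0$ on $L^2$ by lower semicontinuity. Let $f$ be a coordinate function, and take $f_n\to f$ with $r_nD_n(f_n)\to0$. On $\{N^n_{0,s}\le r_n\}$, \eqref{up} gives
\[
\EE^Z(f_n(X_s)-f_n(X_0))^2=2(f_n-K_{0,s}f_n,f_n)\le C(r_n+1)D_n(f_n)\to0 .
\]
Hence $\EE[|X_s-X_0|^2;N^n_{0,s}\le r_n]\to0$. This forces $\PP(X_s=X_0)\ge p$, a contradiction.
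\end{proof}

Theorem \ref{T1} is empty if there is no admissible process. So we fix $r_n$, $\D$ and $\F$ as in Lemma \ref{Lnorm} until the end of Section \ref{S5}.

\begin{prop}\label{Pform}
Every admissible $X$ has $\gamma=\gamma(X)\in(0,\infty)$. Its semigroup is that of a Dirichlet form $\E$ with domain $\F$, which is the pointwise limit on $\F\times\F$ of a subsequence of $\{\E^{1/M}\}_{M\ge1}$ and satisfies
\begin{equation}\label{comp}
\gamma\D(u)\le C\E(u,u),\qquad|\E(u,v)|\le C\gamma\D(u)^{1/2}\D(v)^{1/2}.
\end{equation}
\end{prop}
\begin{proof}
Let $L$ be the generator on $L^2$. If $\gamma=\infty$, Proposition \ref{Pcomp}(i) makes $\D$ vanish on the domain of $L$, and hence everywhere. If $\gamma=0$, Proposition \ref{Pcomp}(ii) and the density of $\F$ make $T_t$ the identity. Both are excluded.

The forms $\E^{1/M}$ are uniformly bounded on the separable Hilbert space $\F$, so a subsequence converges pointwise to a form $\E$. Proposition \ref{Pcomp} gives \eqref{comp}, and thus $(\E,\F)$ is a coercive closed form. The domain of $L$ lies in $\F$, and $\E(u,v)=(-Lu,v)$ for $u$ in it. So the generator of $\E$ extends $L$. Both generate contraction semigroups, so they coincide. The semigroup and its adjoint are Markovian because $\mu$ is invariant.
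\end{proof}

\section{Uniqueness}\label{S5}
By Proposition \ref{Pform}, every element of $\fE$ has domain $\F$ and satisfies \eqref{comp} with its own $\gamma$. The next lemma adapts \cite[Theorem 2.1]{BBKT10} to our class of forms.

\begin{lem}\label{Llin}
Let $\B$ be a real linear combination of elements of $\fE$. If $\B(u,u)\ge\delta\D(u)$ on $\F$ for some $\delta>0$, then $\B\in\fE$.
\end{lem}
\begin{proof}
The form $(\B,\F)$ is coercive, closed and non-zero. Regularity, locality and the identities defining $\fE$ are inherited. It remains to prove the Markov property.

Let $u\in\F\cap C(F)$. For $\e,\e'>0$, locality gives $\B((u-\e)^+,(u+\e')^-)=0$. These truncations are bounded in $\F$ and converge weakly to $u^+$ and $u^-$. Taking the two limits successively, we get $\B(u^+,u^-)=0$, and so
\begin{equation}\label{neg}
\B(u,u^-)\le0 .
\end{equation}
If $u_k\to u$ in $\F$, then $u_k^-\to u^-$ weakly. Hence \eqref{neg} holds on all of $\F$.

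Let $U_\alpha$ be the resolvent of $\B$, and let $u=U_\alpha f$ with $f\ge0$. Then
\[
0\le(f,u^-)=\B(u,u^-)-\alpha\|u^-\|^2 ,
\]
so $u\ge0$. Also $\alpha U_\alpha1=1$. The same reasoning applies to the dual form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(i) Let $\E\in\fE$. Its dual $\hat\E(u,v)=\E(v,u)$ lies in $\fE$. By Lemma \ref{Llin}, so does $\B_\theta=\E+\theta(\E-\hat\E)$ for every real $\theta$, because $\B_\theta(u,u)=\E(u,u)$. Applying \eqref{comp} to $\B_\theta$ gives
\[
|\B_\theta(u,v)|\le C\E(u,u)^{1/2}\E(v,v)^{1/2}
\]
with $C$ independent of $\theta$. Letting $\theta\to\infty$ shows that $\E=\hat\E$.

For any $\B,\E\in\fE$, \eqref{comp} gives
\begin{equation}\label{ratio}
\sup_u\frac{\B(u,u)}{\E(u,u)}\le C\inf_u\frac{\B(u,u)}{\E(u,u)},
\end{equation}
where $u$ ranges over the elements of $\F$ with $\D(u)>0$. Given $\E'\in\fE$, let $\lambda=\inf_u\E'(u,u)/\E(u,u)$. For $\delta>0$, the form $\B=\E'-(\lambda-\delta)\E$ lies in $\fE$ by Lemma \ref{Llin}, and for it the infimum in \eqref{ratio} equals $\delta$. Hence
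\[
0\le\E'(u,u)-\lambda\E(u,u)\le C\delta\,\E(u,u)\qquad(u\in\F).
\]
Letting $\delta\to0$ gives $\E'=\lambda\E$.

(ii) Let $X$ be a locally symmetric diffusion and let $\E$ be its form from Proposition \ref{Pform}. The domain of the Feller generator is dense in $C(F)$ and is a core for $L$. It is therefore dense in $\F$, and $\E$ is regular. The identities defining $\fE$ hold for each $\E^t$, and $\E^t(\Theta_nu,\Theta_nu)\le\E^t(u,u)$. By Proposition \ref{Pcomp}, $\F$ contains $1$ and is preserved by $\Theta_n$, and the identities pass to $\E$.

To prove locality, let $A,B\subset F$ be disjoint closed sets. Choose $w$ in the domain of the Feller generator with $w\le0$ on $A$ and $w\ge1$ on $B$. Let $U$ be the number of upcrossings of $[0,1]$ by $w(X)$ up to time $1$. Since $w(X_t)-\int_0^tLw(X_r)\,dr$ is a martingale, Doob's upcrossing argument gives $\EE U\le2\|w\|_\infty+\|Lw\|_\infty$. By stationarity,
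\[
M\,\PP(X_0\in A,\ X_{1/M}\in B)=\EE\,\#\{i<M:X_{i/M}\in A,\ X_{(i+1)/M}\in B\}.
\]
The count is at most $U$, and it vanishes for large $M$ by the continuity of paths. So the left side tends to $0$. Hence $\E(u,v)=0$ for bounded $u,v\in\F$ with disjoint supports, and truncation removes the boundedness.

Thus $\E\in\fE$. By (i), two locally symmetric diffusions satisfy $T'_t=T_{\lambda t}$ on $L^2$. The same holds on $C(F)$ because $\mu$ has full support.
\end{proof}

\section{Existence and Convergence}\label{S6}
We now add Assumption \ref{A2}, and allow $C$ to depend also on $\sup_nb_n$. By induction and (S), each $\QQ_m$ is face-connected, so each $G_m$ is connected. We write $W=W^m$. This walk has an independent rate-one clock for each $j\in I$, and when clock $j$ rings, $W$ is resampled uniformly in its $\sim_j$-class.

\subsection{Folding the Random Walk}
The facets of level $m$ are cut out by the hyperplanes $x_i\in\frac12\ell_m\mathbb Z$ and $x_i\pm x_j\in\ell_m\mathbb Z$. This family increases with $m$. So for $k\le m$, each chamber of level $m$ lies in one chamber of level $k$. The isometries $\iota_{c'}\iota_c^{-1}$ between chambers of level $k$ preserve the chambers of level $m$ and the types of their vertices. We may therefore write
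\[
W=(Y^k,Z^k),
\]
where $Y^k\in\CC_k$ contains $W$, and $Z^k$ records the position of $W$ inside $Y^k$.

When clock $j$ rings, consider the facet of $W$ opposite its vertex of type $j$. If it lies in the facet of $Y^k$ opposite the vertex of type $i$, we speak of a \emph{$k$-event of type $i$}. In that case $Z^k$ stays fixed and $Y^k$ is resampled in its $\sim_i$-class. Otherwise $Y^k$ stays fixed and $Z^k$ moves by a rule which does not involve $Y^k$. Which case occurs, and the type $i$, depend only on $j$ and $Z^k$.

Thus $Z^k$ and the $k$-events evolve autonomously. Given them, $Y^k$ is a Markov chain whose successive transition matrices are the corresponding $P_i$. These are doubly stochastic, so the semigroup of $W$ commutes with $\Theta_k$.

A \emph{$k$-cycle} is a run of successive $k$-events, stopped as soon as all types have occurred. The type-$i$ vertex of $Y^k$ changes only at $k$-events of type $i$. Hence $W$ moves by at most $C\ell_k$ during a complete or incomplete $k$-cycle. For $1\le k\le m$ there are at least two level-$k$ vertices of each type. Since $G_m$ is connected, $k$-events of every type occur infinitely often. In particular, every facet of a chamber of level $k$ contains a facet of one of its subchambers of level $m$. These subchambers form a connected subgraph of $G_m$, being the image of $G_m$ under folding.

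The next lemma uses a familiar device for products of averaging matrices.

\begin{lem}\label{Lpos}
For each integer $R\ge1$ there is $\delta(R)>0$, depending only on $R$ and $d$, with the following property. Given any sequence of $k$-events which consists of $R$ cycles, $Y^k$ moves from $c$ to any prescribed $c'$ within graph distance $R$ of $c$ with probability at least $\delta(R)$.
\end{lem}
\begin{proof}
The support of the law of $Y^k$ never shrinks, and each cycle adds all its neighbours. So the final support contains $c'$. It lies within distance $CR\ell_k$ of $c$, so it has at most $CR^d$ elements. The least positive mass can decrease only at a step where the support grows, and then at most by a factor $2$. We may take $\delta(R)=2^{-CR^d}$.
\end{proof}

\subsection{Coupling}
Two walks $W,\tilde W$ with $Z^k=\tilde Z^k$ can be run with the same $Z^k$ and the same $k$-events, resampling $Y^k$ and $\tilde Y^k$ independently. We call this the \emph{$k$-coupling}. All couplings below are concatenations of these at stopping times.

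\begin{lem}\label{Lmod}
Let $1\le k\le m$. For any two starting points there are a coupling and a finite stopping time $\tau$ such that $Z^k_\tau=\tilde Z^k_\tau$ and
\[
\EE\sup_{t\le\tau}\bigl(|W_t-W_0|+|\tilde W_t-\tilde W_0|\bigr)\le C\ell_k .
\]
\end{lem}
\begin{proof}
Trivially $Z^m=\tilde Z^m$. Suppose that $Z^l=\tilde Z^l$ for some $l>k$. The chambers of level $l$ in one chamber of level $l-1$ form a connected graph with at most $R=\sup_nb_n^d$ vertices. Run the $l$-coupling in blocks of $R$ cycles. By Lemma \ref{Lpos} and conditional independence, at the end of each block $Y^l$ and $\tilde Y^l$ occupy the same position in their chambers of level $l-1$ with probability at least $\delta(R)$. In that case $Z^{l-1}=\tilde Z^{l-1}$, and we go to the next level. The expected maximal displacement in this stage is at most $CR\ell_l/\delta(R)$. Summing over $l>k$ completes the proof.
\end{proof}

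\begin{lem}\label{Lspace}
For every $\e>0$ there is $\eta>0$ such that, for all large $m$, two walks started within distance $\eta$ can be coupled with $\PP(\sup_{t\ge0}|W_t-\tilde W_t|>\e)\le\e$.
\end{lem}
\begin{proof}
Call two elements of $\CC_m$ \emph{$k$-close} if a path in $G_m$ of Euclidean diameter at most $\ell_k$ joins them. From $k$-close starting points we make the following trial.

Run the coupling of Lemma \ref{Lmod}, and abort if either walk moves more than $C\ell_k$. For large $C$, we reach $\tau$ with probability at least $1/2$. At that time the walks are joined by a path of diameter at most $C\ell_k$. So $Y^k$ and $\tilde Y^k$ are within graph distance $R$, for a constant $R$. Now run the $k$-coupling for $R$ cycles. By Lemma \ref{Lpos}, $W=\tilde W$ at the end with conditional probability at least $\delta(R)^2$. If so, we keep the walks together for ever.

Whatever the outcome, the two trajectories and the initial joining path have total diameter at most $C\ell_k\le\ell_{k-r}$, where $r$ is a fixed integer with $2^r\ge C$. So the walks stay $(k-r)$-close during the trial, and after a failure we can try again at level $k-r$. Starting from $(k+qr)$-close points, we can make $q$ trials. With probability at least $1-(1-\delta(R)^2/2)^q$ the walks coalesce without ever being more than $\ell_k$ apart.

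Finally, suppose that the starting points are at distance less than $\ell_p$, where $1\le p\le m$. Their cubes of level $p$ intersect. By Lemma \ref{Lloc}, their chambers of level $p$ are joined by a path in $G_p$ of diameter at most $C\ell_p$. By the two facts on subchambers noted before Lemma \ref{Lpos}, this path lifts to $G_m$. So the points are $(k+qr)$-close if $p$ is large. It remains to choose $k$ and $q$ large, and then $p$.
\end{proof}

\subsection{Tightness}
Let $\tau_*=\inf\{t:|W_t-W_0|>\frac14\operatorname{diam}F\}$ and $\alpha_m=\max_x\EE^x\tau_*$. This is finite for large $m$.

\begin{lem}\label{Ltime}
For every $\e>0$ there is $s>0$ such that, for all large $m$,
\[
\max_x\PP^x\Bigl(\sup_{t\le s\alpha_m}|W_t-x|>\e\Bigr)\le\e .
\]
\end{lem}
\begin{proof}
Fix $k$ so large that three conditions hold. First, the displacement in Lemma \ref{Lmod} exceeds $\e/2$ with probability at most $\e/2$. Second, an incomplete $k$-cycle moves $W$ by less than $\e/2$. Third, chambers of level $k$ have diameter less than $\frac14\operatorname{diam}F$.

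Suppose that $\PP^x(\sup_{r\le t}|W_r-x|>\e)>\e$ for some $x$ and $t$. Let $\tilde W$ start at any $y$. Couple it to $W$ as in Lemma \ref{Lmod}, and use the $k$-coupling after $\tau$. With probability at least $\e/2$, the walk $W$ stays within $\e/2$ of $x$ up to $\tau$ and gets further than $\e$ from $x$ by time $t$. On this event, $(\tau,t]$ contains $k$-events of all types, and $\tilde W$ shares them.

So from every starting point a $k$-cycle is completed by time $t$ with probability at least $\e/2$. Its mean duration is therefore at most $2t/\e$. Let $R$ be the diameter of $G_k$. For each $y$, some chamber of level $k$ lies at distance more than $\frac14\operatorname{diam}F$ from $y$. By Lemma \ref{Lpos}, each block of $R$ cycles ends in that chamber with conditional probability at least $\delta(R)$. Hence $\alpha_m\le2Rt/(\e\delta(R))$. Any $s<\e\delta(R)/(2R)$ has the required property.
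\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $f\in C(F)$ put $T^m_tf(x)=\EE^xf(W^m_{\alpha_mt})$. These functions are asymptotically equicontinuous in $x$ by Lemma \ref{Lspace}, and in $t$ by Lemma \ref{Ltime}. The sets $\CC_m\subset F$ become dense. By the Arzel\`a--Ascoli argument, every subsequence has a further subsequence along which
\[
\max_{x\in\CC_m}|T^m_tf(x)-T_tf(x)|\to0
\]
locally uniformly in $t$, for every $f\in C(F)$. The limit $\{T_t\}$ is a strongly continuous Markov semigroup on $C(F)$, and it commutes with every $\Theta_k$.

By \cite[Theorem 4.2.11]{EK86}, this convergence of semigroups implies that $W^m_{\alpha_m\cdot}$ converges in law to the corresponding Feller process whenever the starting points converge. The jumps have size at most $C\ell_m$, so the limit has continuous paths. It is not constant, because $\PP^x(\tau_*\le2\alpha_m)\ge1/2$. Thus it is a locally symmetric diffusion.

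Fix one such limit $X$, with semigroup $\{T_t\}$. By Theorem \ref{T1}, it is symmetric, and every subsequential limit has semigroup $\{T_{\lambda t}\}$ for some $\lambda>0$. Choose $f\in C(F)$ not fixed by $\{T_t\}$. By the spectral theorem, $\varphi(t)=(f,T_tf)$ is strictly decreasing. Let $\varphi_m(t)$ be the average of $fT^m_tf$ over $\CC_m$. Along a subsequence with limit $\{T_{\lambda t}\}$, we have $\varphi_m(t)\to\varphi(\lambda t)$ locally uniformly. So for all large $m$ there is a least $t_m$ with $\varphi_m(t_m)=\varphi(1)$, and $t_m\to1/\lambda$ along that subsequence. With $\beta_m=\alpha_mt_m$, every subsequence of $W^m_{\beta_m\cdot}$ has a further subsequence converging to $X$. This proves the theorem.
\end{proof}

\section{Examples}\label{S7}

\begin{exa}[Generalized Sierpi\'nski carpets]\label{E1}
Let all $\Pat_n$ equal one pattern satisfying (H1)--(H4) of \cite{BBKT10}. Then (S) and Assumption \ref{A2} are immediate. To get (ND) at $x$, choose a vertex of the level-$2$ grid in $(0,1)^d$ which lies in the same level-$1$ cubes as $x$, and apply (H3) to the cube of side $2\ell_2$ centred there.

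A form which is invariant in the sense of \cite[Definition 2.15]{BBKT10} is a sum of contributions of the level-$n$ cells, and these correspond under all isometries between cells. By polarization, $\E(w,u)=\E(w,\Theta_nu)$ whenever $w=\Theta_nw$. So the forms considered in \cite{BBKT10} belong to our class $\fE$, and the diffusion of Theorem \ref{T2} is the Brownian motion of Barlow--Bass.
\end{exa}

\begin{exa}[Homogeneous random carpets]
Choose each $\Pat_n$ from a finite list of patterns as in Example \ref{E1}; compare \cite{HKKZ00}. Theorems \ref{T1} and \ref{T2} hold for every sequence of choices. No stationarity of the sequence is needed.
\end{exa}

\begin{exa}[Borderless carpets]
Let $b_n=5$ and index the cubes by $a\in\{0,\dots,4\}^d$. Keep $a$ if $a\ne(2,\dots,2)$ and at most one coordinate of $a$ lies in $\{0,4\}$. The resulting carpet misses every edge of the unit cube. Condition (S) and Assumption \ref{A2} are clear.

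For (ND), note that the indices of the grid cubes containing a given point form a box with at most two values in each coordinate. If $0$ or $4$ occurs in the box, then the box misses the centre. Moving extreme coordinates inwards, where the box allows it, joins all kept indices of the box. Otherwise the kept indices form a hypercube graph with at most one vertex removed, which is connected or empty.

So Brownian motion exists and is unique in every dimension $d\ge2$. The same holds if this pattern is mixed, in any order, with finitely many patterns from Example \ref{E1}.
\end{exa}

\begin{exa}[Unbounded patterns]
Let $b_n\ge3$ be arbitrary odd integers, and let $\Pat_n$ omit only the central cube. For $d=2$ these are the carpets of Mackay--Tyson--Wildrick \cite{MTW13}, which may have zero or positive area. Theorem \ref{T1} applies to all of them.
\end{exa}

\end{document}
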